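\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cS{\mathcal{S}}
\newcommand\nor[2]{\|#1\|_{#2}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{hypo}{Assumption}

\title{Stabilization of the cubic and energy-critical nonlinear Schr\"odinger equations on all compact manifolds of dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We establish exponential stabilization in $H^1$, for data of any size, of the defocusing Schr\"odinger equation with cubic and quintic terms on an arbitrary compact manifold of dimension $3$. The only hypothesis is the geometric control condition. Earlier large data results on such manifolds were limited to the cubic equation and required a bilinear Strichartz estimate. Our proof uses no well-posedness theory on the manifold. It rests on an estimate, valid for all bounded weak solutions, which says that concentration occurs in only a small proportion of the semiclassical time intervals. We also prove unique continuation for these solutions.
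\end{abstract}

{\bf Key words.} Stabilization, Energy-critical Schr\"odinger equation, Geometric control, Unique continuation

\vspace{0.2cm}{\bf AMS subject classifications.} 93D15, 35Q55, 93B07, 35B60
\tableofcontents

\section*{Introduction}

Let $M$ be a smooth compact connected Riemannian manifold of dimension $3$, without boundary. This article concerns the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u=f(u),\qquad f(u)=u+\alpha|u|^2u+\beta|u|^4u,\qquad \alpha,\beta\geq0,
\end{equation}
whose energy is
$$E(u)=\frac12\nor{u}{H^1}^2+\frac\alpha4\nor{u}{L^4}^4+\frac\beta6\nor{u}{L^6}^6 .$$
It is energy-critical when $\beta>0$. Given a real function $a\in C^\infty(M)$, set $\omega=\{a\neq0\}$ and consider the damped equation
\begin{equation}\label{damped}
i\partial_tu+\Delta u-B\partial_tu=f(u),\qquad u(0)=u_0\in H^1,\qquad B=a(1-\Delta)^{-1}a .
\end{equation}
Formally, $\frac{d}{dt}E(u)=-\nor{a\partial_tu}{H^{-1}}^2$. We ask whether the energy decays exponentially under the following condition, which is sufficient for the linear equation by the work of G.~Lebeau \cite{Leb}.

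\begin{hypo}\label{gcc}
Geometric control: for some $T_0>0$, all geodesic segments of length $T_0$ meet $\omega$.
\end{hypo}

The damping in (\ref{damped}) was introduced by B.~Dehman, P.~G\'erard and G.~Lebeau \cite{DGL}, who treated surfaces. In dimension $3$, C.~Laurent \cite{Lau} proved exponential decay for the cubic equation under Assumption \ref{gcc} and two further hypotheses. One is a unique continuation property. The other is a bilinear Strichartz estimate with a loss of less than one derivative, which holds on tori, $S^3$ and $S^2\times S^1$. On these manifolds, C.~Loyola \cite{Loy} recently removed the unique continuation hypothesis. For the quintic equation, local stabilization on $\R^3$ is studied in \cite{BCCD}. The critical Klein--Gordon equation on a compact manifold is treated in \cite{LauKG}, under a stronger geometric condition.

These works all rely on a stable Cauchy theory in the energy space. On a general $M$, the Strichartz estimates of N.~Burq, P.~G\'erard and N.~Tzvetkov \cite{BGT} lose too many derivatives to provide one, even for the cubic equation. For the quintic equation such a theory has been developed on special manifolds \cite{IP,PTW,Herr,HS}, while in general one constructs weak solutions (see for instance \cite{CLSZ}). We therefore work with weak solutions.

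A \emph{weak solution} of (\ref{nls}) or (\ref{damped}) on an interval $I$ is a weakly continuous map $u:I\to H^1$, with $\partial_tu\in L^2_{loc}(I,H^{-1})$, which solves the equation in the sense of distributions. We call a weak solution of (\ref{damped}) on $[0,+\infty[$ \emph{dissipative} if there is a function $\cE\geq0$ with $\cE(0)=E(u_0)$ such that
\begin{equation}\label{diss}
\left\{\begin{array}{ll}
E(u(t))\leq\cE(t)\leq2E(u(t))&\text{for almost every }t,\\[1mm]
\cE(t)+\int_s^t\nor{a\partial_tu}{H^{-1}}^2\leq\cE(s)&\text{for all }0\leq s\leq t.
\end{array}\right.
\end{equation}
This is a relaxed energy inequality. It holds, with $\cE=E(u)$, for any solution satisfying the energy identity, such as those of \cite{Lau,Loy}.

\begin{theorem}\label{thmstab}
Let $\alpha,\beta\geq0$.

(i) For every $u_0\in H^1$, equation (\ref{damped}) has a dissipative solution. If $\beta=0$, it is the only weak solution.

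(ii) Suppose Assumption \ref{gcc} holds. Then there is $\gamma>0$ and, for each $R_0>0$, a constant $C$ such that every dissipative solution with $\nor{u_0}{H^1}\leq R_0$ satisfies
$$\nor{u(t)}{H^1}\leq Ce^{-\gamma t}\nor{u_0}{H^1},\qquad t\geq0 .$$
\end{theorem}

Thus the stabilization theorems of \cite{Lau,Loy} extend to every compact manifold of dimension $3$, up to and including the critical exponent. A geometric hypothesis is needed in this generality: on $S^3$, the conclusion fails for the cubic equation if the support of $a$ misses a geodesic \cite{Lau}. We do not prove uniqueness when $\beta>0$, and our method does not estimate $C$ in terms of $R_0$.

The proof has two main ingredients. The first is a unique continuation theorem which assumes nothing beyond the energy bound.

\begin{theorem}\label{thmuc}
Suppose Assumption \ref{gcc} holds. If $u$ is a weak solution of (\ref{nls}) on an open interval $I$ and $\partial_tu=0$ on $I\times\omega$, then $u=0$.
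\end{theorem}

The second replaces the Cauchy theory and needs no geometric assumption. For $A>0$, let $\cS_A$ be the set of weakly continuous maps $u$ from $[0,3]$ to the closed unit ball of $H^1$ such that
\begin{equation}\label{forced}
i\partial_tu+\Delta u=f(u)+g
\end{equation}
for some $\alpha,\beta\in[0,A]$ and some $g$ with $\nor{g}{L^2([0,3],H^1)}\leq1$. We write $P_N$ for a smooth cut-off to frequencies of dyadic size $N$.

\begin{theorem}\label{thmlin}
For every $A>0$,
\begin{gather}
\sup_{u\in\cS_A}\ \sum_NN\nor{P_Nu}{L^2([1,3],L^6)}^2<+\infty,\label{lin1}\\
\lim_{N_0\to\infty}\ \sup_{u\in\cS_A}\ \sum_{N\geq N_0}N\nor{P_Nf(u)}{L^2([2,3],L^{6/5})}^2=0.\label{lin2}
\end{gather}
\end{theorem}

Estimate (\ref{lin1}) is the endpoint Strichartz bound of \cite{BGT} for free waves, here obtained for all weak solutions of the critical equation. Estimate (\ref{lin2}) says that the nonlinear term is negligible at high frequency, in exactly the norm required by observability.

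Here is the idea. A wave of frequency $N$ crosses $M$ in a time of order $1/N$, and on this time scale the Strichartz and observability estimates have no loss. The nonlinearity matters only when $u$ concentrates at scale $1/N$. One concentration lasts a time $N^{-2}$ but may deflect a fixed amount of energy. We must therefore show that there are $o(N)$ of them per unit time. A concentration is modelled on a solution on $\R^3$, which scatters by the theorem of J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka and T.~Tao \cite{CKSTT}. So it has a nonzero incoming free wave. We show that, apart from rare exceptions, the nonlinearity cannot create this incoming wave within a time $K/N$. It was then already present in the free evolution of the earlier state. Finally, a free wave concentrates a bounded number of times during a time $K/N$, with a bound independent of $K$, because its components reach a conjugate point at different times. Taking $K$ large gives the result.

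Several tools are borrowed. The concentration frequency of Section \ref{secest} is an analogue of the dissipation wavenumber of A.~Cheskidov and R.~Shvydkoy \cite{CS}. The recursion on frequency tails is in the spirit of B.~Dodson's long-time Strichartz estimates \cite{Dod}. Extinction lemmas for concentrating waves appear in \cite{IP}, and for variable metrics in the work of C.~Jao \cite{Jao}. Deducing unique continuation from analyticity in time is the strategy of Laurent and Loyola \cite{LL,Loy}, where it is combined with the theorem of Tataru, Robbiano--Zuily and H\"ormander (see \cite{Tat,RZ}). We give short direct proofs of the cases we need.

Throughout, $C$ may change from line to line, and subscripts indicate dependence on additional parameters. We write $\nor{\cdot}{p}$ for the norm of $L^p(M)$, and $L^pX$ for $L^p(I,X)$ when the interval $I$ is clear.

\section{Some linear and nonlinear estimates}\label{secest}

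\subsection{Spectral cut-offs}

The letters $N,L$ denote powers of $2$, and sums over them start at $1/2$. Fix a real $\chi\in C_0^\infty([-2,2])$ equal to $1$ on $[-1,1]$. Put $P_{\leq N}=\chi(-N^{-2}\Delta)$ for $N\geq1$, $P_{\leq N}=0$ for $N<1$, and
$$P_{>N}=1-P_{\leq N},\qquad P_N=P_{\leq N}-P_{\leq N/2},\qquad \widetilde P_N=P_{N/2}+P_N+P_{2N}.$$
Then $P_N=P_N\widetilde P_N$, and $P_L=P_LP_{>N}$ for $L\geq4N$. For $N\geq2$ we have $P_N=\varphi(-N^{-2}\Delta)$, where $\varphi=\chi-\chi(4\,\cdot)$.

For $m\in C_0^\infty(\R)$, $m(-h^2\Delta)$ is a semiclassical pseudodifferential operator with principal symbol $m(|\xi|^2)$, see \cite{BGT,Zw}. In particular its kernel $K_h$ has the following property.
\begin{itemize}
\item[(K)] For every $k$, $|K_h(x,x')|\leq C_kh^{-3}(1+d(x,x')/h)^{-k}$. In normal coordinates, $h^3K_h(hy,hy')$ converges to the kernel of $m(-\Delta_{\R^3})$, locally uniformly in $(y,y')$ and uniformly in the center.
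\end{itemize}
We use freely the Bernstein inequalities: for $1\leq p\leq q\leq\infty$,
\begin{gather*}
\nor{m(-h^2\Delta)u}{q}+h\nor{\nabla m(-h^2\Delta)u}{q}\leq Ch^{3/q-3/p}\nor{u}{p},\\
\nor{P_{>N}u}{p}\leq CN^{-1}\nor{u}{W^{1,p}} .
\end{gather*}
The Littlewood--Paley theorem and the symbolic calculus give
\begin{gather}
\nor{u}{6}^2\leq C\sum_N\nor{P_Nu}{6}^2,\qquad \sum_N\nor{P_NF}{6/5}^2\leq C\nor{F}{6/5}^2,\label{LP}\\
\nor{[a,P_N]u}{2}\leq C_sN^{-1-s}\nor{u}{H^s},\qquad s\in\R .\label{comm}
\end{gather}

\subsection{The linear equation}

By \cite[Lemma 2.5]{BGT}, there is $c_0>0$ such that
\begin{equation}\label{disp}
\nor{P_Ne^{it\Delta}}{L^1\to L^\infty}\leq C\min(N^3,|t|^{-3/2}),\qquad|t|\leq c_0/N .
\end{equation}
Let $w,F,g\in L^2(I,H^s)$, for some $s\in\R$, satisfy $i\partial_tw+\Delta w=F+g$. By (\ref{disp}) and \cite{KT}, on any subinterval $J$ of length at most $K/N$,
\begin{multline}\label{strich}
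\nor{P_Nw}{L^\infty(J,L^2)}+\nor{P_Nw}{L^2(J,L^6)}\\
\leq C_K\Big(\inf_J\nor{P_Nw}{2}+\nor{P_NF}{L^2(J,L^{6/5})}+\nor{P_Ng}{L^1(J,L^2)}\Big).
\end{multline}

\begin{lemma}\label{lmlinear}
Let $w$ be as above, with $I$ bounded. The constants $C$ below do not depend on $I$. If $N|I|\geq1$, then
\begin{equation}\label{strichI}
\nor{P_Nw}{L^2L^6}\leq C\big(N^{1/2}\nor{P_Nw}{L^2L^2}+\nor{P_NF}{L^2L^{6/5}}+N^{-1/2}\nor{P_Ng}{L^2L^2}\big).
\end{equation}
If $|I|\geq1$, then for every $N_*$,
\begin{equation}\label{tail}
\sum_{N\leq N_*}N\nor{P_{>N}w}{L^2L^6}^2\leq C\Big(\nor{w}{L^2H^1}^2+\nor{g}{L^2L^2}^2+\sum_{N\leq N_*}N\nor{P_{>N}F}{L^2L^{6/5}}^2\Big).
\end{equation}
Under Assumption \ref{gcc}, if $N$ is large enough and $N|I|\geq T_0$, then
\begin{equation}\label{obs}
\nor{P_Nw}{L^2L^2}\leq C\big(\nor{aP_Nw}{L^2L^2}+N^{-1/2}\nor{P_NF}{L^2L^{6/5}}+N^{-1}\nor{P_Ng}{L^2L^2}\big).
\end{equation}
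\end{lemma}

\begin{proof}
Cut $I$ into intervals of length between $1/N$ and $2/N$. Square (\ref{strich}), bound the infimum by the mean and add. This is (\ref{strichI}). With (\ref{LP}) it gives
$$\nor{P_{>N}w}{L^2L^6}^2\leq C\sum_{L\geq N}\big(L\nor{P_Lw}{L^2L^2}^2+L^{-1}\nor{P_Lg}{L^2L^2}^2\big)+C\nor{P_{>N/4}F}{L^2L^{6/5}}^2 .$$
Multiplying by $N$ and summing yields (\ref{tail}).

By Assumption \ref{gcc} and compactness, $\int_0^{T_0}a^2(\exp_x(2s\xi))\,ds\geq c>0$ for $1/2\leq|\xi|\leq2$. Egorov's theorem and G\aa rding's inequality then give Lebeau's estimate \cite{Leb}: for large $N$,
$$\nor{P_N\phi}{2}^2\leq CN\int_0^{T_0/N}\nor{ae^{it\Delta}P_N\phi}{2}^2\,dt .$$
Cut $I$ into intervals $J$ of length between $T_0/N$ and $2T_0/N$. By (\ref{strich}), on each $J$ the function $P_Nw$ differs from a free wave by at most
$$C\big(\nor{P_NF}{L^2(J,L^{6/5})}+N^{-1/2}\nor{P_Ng}{L^2(J,L^2)}\big)$$
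in $L^\infty(J,L^2)$. This proves (\ref{obs}) on $J$, and we add the squares.
\end{proof}

The next lemma goes beyond the range of (\ref{disp}). It is proved in Appendix \ref{appfree}. It is essential that $C$ in (ii) does not depend on $K$.

\begin{lemma}\label{lmfree}
(i) If $0<c<K$, then
$$\lim_{L\to\infty}\ \sup_{c/L\leq|t|\leq K/L}L^{-3}\nor{P_Le^{it\Delta}}{L^1\to L^\infty}=0 .$$
(ii) There is $C$, depending only on $M$, such that for $K,\delta>0$, $L\geq L_0(K,\delta)$ and $\nor{\phi}{H^1}\leq1$,
$$\big|\{t\in[0,K/L]:\ \nor{P_Le^{it\Delta}\phi}{\infty}\geq\delta L^{1/2}\}\big|\leq C\delta^{-2}\nor{\widetilde P_L\phi}{2}^2 .$$
\end{lemma}

\subsection{The nonlinear term}

For $u\in H^1$ and $0<\eta\leq1$, the \emph{concentration frequency} $\Lambda_\eta(u)$ is the largest $N$ such that $\nor{P_Nu}{\infty}\geq\eta N^{1/2}$, or $1$ if there is none. It is finite because $\nor{P_Nu}{\infty}\leq CN^{1/2}\nor{P_Nu}{H^1}$.

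\begin{lemma}\label{lmnonlin}
If $\nor{u}{H^1}\leq1$ and $\alpha,\beta\in[0,A]$, then
\begin{gather}
\nor{P_{>N}f(u)}{1}\leq C_AN^{-1/2},\label{fL1}\\
\nor{P_{>N}f(u)}{6/5}\leq C_A\eta^{2/3}\sum_{L\leq N}\frac LN\nor{P_{>L}u}{6}+C_A\min\Big(1,\frac{\Lambda_\eta(u)}N\Big).\label{f65}
\end{gather}
\end{lemma}

\begin{proof}
For $n\leq5$ and $(q,r)=(3,1)$ or $(6,6/5)$, we have
\begin{equation}\label{product}
\nor{P_{>N}(u_1\cdots u_n)}{r}\leq C\sum_i\Big(\prod_{j\neq i}\nor{u_j}{6}\Big)\sum_{L\leq N}\frac LN\nor{P_{>L}u_i}{q}.
\end{equation}
Indeed, replacing each $u_i$ by $P_{\leq N}u_i$ makes an error bounded by the terms $L=N$. The truncated product is estimated in $W^{1,r}$, using $\nor{P_{\leq N}u_i}{W^{1,q}}\leq C\sum_{L\leq N}L\nor{P_{>L}u_i}{q}$. Since $\nor{P_{>L}u}{3}\leq CL^{-1/2}$, (\ref{fL1}) follows.

Put $\Lambda=\Lambda_\eta(u)$, $v=P_{\leq\Lambda}u$ and $w=P_{>\Lambda}u$. We bound $w$ as in the refined Sobolev inequality of \cite{GMO}. For $\lambda>0$ and $c$ small, the blocks $P_Nu$ with $\Lambda<N\leq c\lambda^2/\eta^2$ add up to at most $\lambda/2$. Hence
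$$|\{|w|>\lambda\}|\leq C\lambda^{-2}\sum_{N>c\lambda^2/\eta^2}\nor{P_Nu}{2}^2 .$$
Integrating against $\lambda^5d\lambda$ gives $\nor{w}{6}\leq C\eta^{2/3}$.

Now expand $|v+w|^4(v+w)$. By (\ref{product}), the monomials with at least two factors $w$ or $\bar w$ contribute the first term of (\ref{f65}). Let $F$ be the rest of $f(u)$. We have $\nor{F}{6/5}\leq C_A$ and
$$\nor{\nabla F}{6/5}\leq C_A\big(1+\nor{\nabla v}{6}+\nor{v}{12}^4\nor{\nabla w}{2}\big)\leq C_A\Lambda ,$$
which gives the second term.
\end{proof}

\section{Existence of solutions to the damped equation}

\begin{proof}[Proof of Theorem \ref{thmstab} (i)]
Let $\Pi_k$ be the projector on the first $k$ eigenfunctions of $\Delta$. Since $B$ is self-adjoint,
$$(i-\Pi_kB)\partial_tu_k=-\Delta u_k+\Pi_kf(u_k),\qquad u_k(0)=\Pi_ku_0,$$
is an ordinary differential equation in the range of $\Pi_k$. It satisfies the energy identity. So $u_k$ is global and bounded in $L^\infty H^1$, $B\partial_tu_k$ is bounded in $L^2H^1$, and $\partial_tu_k$ is bounded in $L^2_{loc}H^{-1}$. By Ascoli's theorem, a subsequence converges in $C([0,T],L^q)$ for all $T$ and all $q<6$. The limit is a weak solution, and by lower semicontinuity
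\begin{equation}\label{enineq}
E(u(t))+\int_0^t\nor{a\partial_tu}{H^{-1}}^2\leq E(u_0),\qquad t\geq0 .
\end{equation}

To obtain (\ref{diss}), we restart this construction whenever half of the energy is missing. Let $s_0=0$. Given $s_j$ and $u(s_j)$, continue $u$ by a weak solution satisfying (\ref{enineq}) from time $s_j$, and set
$$\cE(t)=E(u(s_j))-\int_{s_j}^t\nor{a\partial_tu}{H^{-1}}^2,\qquad s_{j+1}=\inf\{t>s_j:\ E(u(t))<\cE(t)/2\}.$$
We keep $u$ on $[s_j,s_{j+1}]$ and $\cE$ on $[s_j,s_{j+1}[$, and we stop if $s_{j+1}=+\infty$. The function $E(u(t))$ is lower semicontinuous. Hence $s_{j+1}>s_j$, and $E(u(s_{j+1}))\leq\frac12\cE(s_{j+1}^-)$ when $s_{j+1}$ is finite. If the $s_j$ have a finite limit, then $u(t)\to0$ in $H^1$ at that time, and we continue $u$ and $\cE$ by $0$. In all cases (\ref{diss}) holds.

For uniqueness when $\beta=0$, we follow the Yudovich argument of \cite{BGT}. Let $u,v$ be weak solutions with the same data. Here $f(u)$ and $f(v)$ are locally bounded in $W^{1,6/5}$. By (\ref{tail}), the function $S^2=1+\sum N(\nor{P_Nu}{6}^2+\nor{P_Nv}{6}^2)$ is locally integrable in time. For $q\geq3$,
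$$\nor{u}{2q}\leq C\sum_NN^{1/2-3/(2q)}\nor{P_Nu}{6}\leq C\sqrt q\,S,$$
and the same holds for $v$. The operator $i-B$ is invertible on every $H^s$, and $(i-B)^{-1}=-i+R$, where $R=-iB(i-B)^{-1}$ gains two derivatives. With $z=u-v$ and $G=f(u)-f(v)$, we get
$$\partial_tz=i\Delta z-iG+R(G-\Delta z),\qquad\nor{R(G-\Delta z)}{2}\leq C\nor{z}{2}.$$
Since $z$ is bounded in $L^6$, H\"older's inequality shows that $y=\nor{z}{2}^2$ satisfies $y'\leq CqS^2y^{1-3/(2q)}$. Thus $y(t)\leq(C\int_0^tS^2)^{2q/3}$. Letting $q\to\infty$ gives $y=0$ for small $t$, and then for all $t$ by iteration.
\end{proof}

\section{Concentration and linearisation}

This section proves Theorem \ref{thmlin}. We fix $A$ and let $u\in\cS_A$. Constants may depend on $M$ and $A$, but never on $u$. The concentration times at frequency $N$ form the closed set
$$Z_N^\eta=\{t\in[1,3]:\ \nor{P_Nu(t)}{\infty}\geq\eta N^{1/2}\}.$$
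We use Duhamel's formula in the form
\begin{equation}\label{duh}
P_Le^{i(t_0-t_2)\Delta}u(t_2)-P_Le^{i(t_0-t_1)\Delta}u(t_1)=-i\int_{t_1}^{t_2}P_Le^{i(t_0-t)\Delta}\big(f(u)+g\big)dt .
\end{equation}
The contribution of $g$ is at most $CL^{1/2}|t_2-t_1|^{1/2}$ in $L^\infty$. For the other term, (\ref{fL1}) gives
\begin{equation}\label{far}
\nor{P_Le^{i\tau\Delta}f(u(t))}{\infty}\leq CL^{-1/2}\nor{P_Le^{i\tau\Delta}}{L^1\to L^\infty}.
\end{equation}

\subsection{Every concentration comes from a free wave}

\begin{lemma}\label{lmincoming}
For every $\eta$ there is a dyadic $\delta=\delta(\eta)<1$ with the following property. If $N\geq\delta^{-2}$, $t_0\in Z_N^\eta$ and $\delta/(2N)\leq\tau\leq\delta/N$, then
$$\nor{P_Le^{i\tau\Delta}u(t_0-\tau)}{\infty}\geq\delta L^{1/2}\qquad\text{for some }L\in[\delta N,N/\delta].$$
\end{lemma}

\begin{proof}
Suppose this fails for a sequence $\delta_n\to0$, with corresponding $u_n$, $\alpha_n$, $\beta_n$, $g_n$, $N_n$, $t_n$, $\tau_n$. We may assume $\beta_n\to\beta$. Put $h=1/N_n$, and choose $x_n$ with $|P_{N_n}u_n(t_n,x_n)|\geq\eta h^{-1/2}$. In normal coordinates at $x_n$, define
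$$U_n(s,y)=h^{1/2}u_n(t_n+h^2s,hy),\qquad-\tau_n/h^2\leq s\leq0,\quad|y|\leq c/h .$$
Note that $\tau_n/h^2\geq1/(2\delta_n)\to\infty$. The norms $\nor{\nabla U_n(s)}{L^2}$ and $\nor{U_n(s)}{L^6}$ are uniformly bounded, and
$$i\partial_sU_n+\Delta_nU_n=\beta_n|U_n|^4U_n+\alpha_nh|U_n|^2U_n+h^2U_n+G_n .$$
Here $\Delta_n$ is the Laplacian of the rescaled metric, which tends to the Euclidean metric in $C^\infty_{loc}$, and $\nor{G_n}{L^2L^6}\leq Ch$. By Ascoli's theorem, a subsequence converges in $L^q_{loc}(\R^3)$ for all $q<6$, locally uniformly in $s$. The limit $U$ is a bounded, weakly continuous map from $]-\infty,0]$ to $\dot H^1(\R^3)$, and
\begin{equation}\label{eucl}
i\partial_sU+\Delta U=\beta|U|^4U .
\end{equation}
By (K) and the $L^6$ bound, for all $m\in C_0^\infty(\R)$, $s\leq0$ and $y\in\R^3$,
\begin{equation}\label{convm}
h^{1/2}\big[m(-h^2\Delta)u_n(t_n+h^2s)\big](hy)\longrightarrow\big[m(-\Delta)U(s)\big](y).
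\end{equation}
The choice $m=\varphi$, $s=0$, $y=0$ shows that $U\neq0$.

Fix $\lambda\in2^{\mathbb Z}$ and $s<0$, and let $L=\lambda N_n$. For large $n$ we have $L\in[\delta_nN_n,N_n/\delta_n]$ and $h^2|s|\leq\tau_n\leq c_0/L$. Apply (\ref{duh}) with $t_0=t_n$, $t_1=t_n-\tau_n$ and $t_2=t_n+h^2s$. By our assumption, (\ref{far}) and (\ref{disp}),
\begin{align*}
L^{-1/2}\nor{P_Le^{-ih^2s\Delta}u_n(t_n+h^2s)}{\infty}&\leq\delta_n+C\tau_n^{1/2}+\frac CL\int_{h^2|s|}^\infty\tau^{-3/2}d\tau\\
&\leq o(1)+C\lambda^{-1}|s|^{-1/2}.
\end{align*}
Using (\ref{convm}) with $m(\mu)=\varphi(\mu/\lambda^2)e^{is\mu}$, we obtain
$$\nor{\varphi(-\lambda^{-2}\Delta)e^{-is\Delta}U(s)}{L^\infty(\R^3)}\leq C\lambda^{-1/2}|s|^{-1/2}.$$
By Proposition \ref{propeucl}, $e^{-is\Delta}U(s)$ has a nonzero limit $U_-$ in $\dot H^1$ as $s\to-\infty$. But the last estimate gives $\varphi(-\lambda^{-2}\Delta)U_-=0$ for all $\lambda\in2^{\mathbb Z}$, a contradiction.
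\end{proof}

\subsection{A first count}

\begin{prop}\label{propcount}
For every $\eta$, every $N$ and every interval $J$,
\begin{equation}\label{count}
|Z_N^\eta\cap J|\leq C_\eta N^{-2}(1+N|J|),\qquad\int_1^3\Lambda_\eta(u(t))\,dt\leq C_\eta .
\end{equation}
Moreover,
\begin{equation}\label{tailbound}
\sum_NN\nor{P_{>N}u}{L^2([1,3],L^6)}^2\leq C .
\end{equation}
\end{prop}

\begin{proof}
Let $\delta=\delta(\eta)$ and define
\begin{equation}\label{defe}
e_N(t)=N^2\sum_{\delta N\leq L\leq N/\delta}\nor{\widetilde P_Lu(t)}{2}^2,\qquad\text{so that}\quad\sum_Ne_N(t)\leq C_\eta .
\end{equation}
Apply Lemma \ref{lmincoming}, and then Lemma \ref{lmfree} (ii) with $K=1$ and $\phi=u(t_1)$. For $N$ large in terms of $\eta$, and any $t_1\in[0,3]$, we get
$$\Big|Z_N^\eta\cap\Big[t_1+\frac\delta{2N},t_1+\frac\delta N\Big]\Big|\leq C_\eta N^{-2}e_N(t_1).$$
This gives the first estimate in (\ref{count}), which is trivial for the remaining $N$. Integrating in $t_1$ gives $N|Z_N^\eta|\leq C_\eta\int_0^3e_N$ for large $N$. Hence $\int_1^3\Lambda_\eta\leq2+\sum_NN|Z_N^\eta|\leq C_\eta$.

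Let $Y$ be the sum in (\ref{tailbound}) restricted to $N\leq N_*$. It is finite. Combine (\ref{tail}), (\ref{f65}), Schur's test and the bound $\sum_NN\min(1,\Lambda/N)^2\leq C\Lambda$ to get
$$Y\leq C+C\eta^{4/3}Y+C\int_1^3\Lambda_\eta(u(t))\,dt .$$
Fix $\eta$ with $C\eta^{4/3}\leq1/2$, and let $N_*\to\infty$.
\end{proof}

This proves (\ref{lin1}). It still allows a bounded number of concentrations in each interval of length $1/N$, which is too many for (\ref{lin2}).

\subsection{Concentration is rare}

\begin{prop}\label{proprare}
For all $\eta,\varepsilon>0$ there is $N_0$ such that, for all $u\in\cS_A$,
$$\sum_{N\geq N_0}N\,|Z_N^\eta\cap[2,3]|\leq\varepsilon .$$
\end{prop}

\begin{proof}
Let $\delta=\delta(\eta)$, and let $e_N$ be as in (\ref{defe}). We use a large $K\geq2$ and a small $\kappa>0$, to be chosen in this order. Constants written $C_\eta$ depend on neither.

\emph{Step 1: the nonlinearity is small outside a short set of times.} Given $\eta'$ and $\Theta>1$, set
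$$X_N=\{t\in[1,3]:\ N/\Theta\leq\Lambda_{\eta'}(u(t))\leq\Theta N\},$$
and let $H_N(t)=\nor{P_{>N}f(u(t))}{6/5}$ for $t\in[1,3]\setminus X_N$, with $H_N(t)=0$ otherwise. The sum of $N\min(1,\Lambda/N)^2$ over $N\notin[\Lambda/\Theta,\Theta\Lambda]$ is at most $C\Lambda/\Theta$. So (\ref{f65}) and Proposition \ref{propcount} give
\begin{equation}\label{Hsmall}
\sum_NN\nor{H_N}{L^2(\R)}^2\leq C\eta'^{\,4/3}+C_{\eta'}\Theta^{-1}\leq\kappa ,
\end{equation}
once we fix $\eta'$ small and then $\Theta$ large. From now on, $N$ is large in terms of all these parameters, and $N'=\delta N/4$.

For $t_1\in[1,3]$, let $J=[t_1,t_1+K/N]$. The set $X_{N'}$ is contained in the union of the $Z_L^{\eta'}$ with $N'/\Theta\leq L\leq\Theta N'$. By (\ref{count}),
\begin{equation}\label{Xshort}
|X_{N'}\cap J|\leq C_{\eta,\eta',\Theta,K}\,N^{-2}.
\end{equation}
Call $t_1$ \emph{good} if $N\nor{H_{N'}}{L^2(J)}\leq\kappa^{1/4}$, and \emph{bad} otherwise. By Chebyshev's inequality,
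\begin{equation}\label{bad}
|\{t_1\text{ bad}\}|\leq\kappa^{-1/2}KN\nor{H_{N'}}{L^2(\R)}^2 .
\end{equation}

\emph{Step 2: counting after a good time.} Let $t_1$ be good. Take $t_0\in Z_N^\eta\cap J$ with $t_0\geq t_1+1/N$, and put $t_2=t_0-\delta/N$. Lemma \ref{lmincoming} provides $L\in[\delta N,N/\delta]$ such that the first term of (\ref{duh}) has $L^\infty$ norm at least $\delta L^{1/2}$. We estimate the right-hand side of (\ref{duh}) in $L^\infty$ in three parts.

The term $g$ contributes at most $CL^{1/2}(K/N)^{1/2}$.

For $f(u)$ at times outside $X_{N'}$, we use $P_L=P_LP_{>N'}$, Bernstein's inequality and (\ref{strich}). The contribution is at most
$$C_{\eta,K}L^{3/2}\nor{H_{N'}}{L^2(J)}\leq C_{\eta,K}\,\kappa^{1/4}L^{1/2}.$$

For $f(u)$ at times in $X_{N'}$, note that $\delta^2/L\leq t_0-t\leq K/(\delta L)$. By (\ref{far}) and Lemma \ref{lmfree} (i), the integrand is $o(L^{5/2})$ as $N\to\infty$, uniformly in $u$, $t$ and $t_0$. By (\ref{Xshort}), the contribution is $o(L^{1/2})$.

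We require $C_{\eta,K}\kappa^{1/4}\leq\delta/4$. Then, for large $N$,
$$\nor{P_Le^{i(t_0-t_1)\Delta}u(t_1)}{\infty}\geq\tfrac12\delta L^{1/2}.$$
Lemma \ref{lmfree} (ii), with parameters $K/\delta$ and $\delta/2$, now yields
\begin{equation}\label{goodcount}
\big|Z_N^\eta\cap[t_1+1/N,t_1+K/N]\big|\leq C_\eta N^{-2}e_N(t_1).
\end{equation}

\emph{Step 3: averaging.} For bad $t_1$, the left-hand side of (\ref{goodcount}) is at most $C_\eta KN^{-2}$, by (\ref{count}). Each $t_0\in[2,3]$ lies in $[t_1+1/N,t_1+K/N]$ for a set of $t_1\in[1,3]$ of measure $(K-1)/N$. Integrating in $t_1$ and using (\ref{bad}), we find
$$\frac{K-1}N\,|Z_N^\eta\cap[2,3]|\leq\frac{C_\eta}{N^2}\Big(\int_1^3e_N+K^2\kappa^{-1/2}N\nor{H_{N'}}{L^2(\R)}^2\Big).$$
By (\ref{defe}) and (\ref{Hsmall}), for $N_0$ large,
$$\sum_{N\geq N_0}N\,|Z_N^\eta\cap[2,3]|\leq C_\eta\big(K^{-1}+K\kappa^{1/2}\big).$$
This is at most $\varepsilon$ if we take $K$ large and then $\kappa$ small.
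\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmlin}]
By (\ref{f65}) and (\ref{tailbound}), for $N_1\geq2$,
\begin{align*}
\sum_{N\geq N_0}N\nor{P_{>N}f(u)}{L^2([2,3],L^{6/5})}^2&\leq C\eta^{4/3}+C\int_2^3\min\Big(\Lambda_\eta,\frac{\Lambda_\eta^2}{N_0}\Big)dt\\
&\leq C\eta^{4/3}+C\sum_{N\geq N_1}N|Z_N^\eta\cap[2,3]|+C\frac{N_1^2}{N_0}.
\end{align*}
Choose $\eta$ small, then $N_1$ by Proposition \ref{proprare}, then $N_0$ large. Since $P_N=P_NP_{>N/4}$, this proves (\ref{lin2}).
\end{proof}

\section{Propagation of compactness}

\begin{prop}\label{propcompact}
Suppose Assumption \ref{gcc} holds. Let $u_n\in\cS_A$ satisfy $u_n\to0$ in $L^2([0,3],L^2)$ and $a\partial_tu_n\to0$ in $L^2([0,3],H^{-1})$. Then $u_n\to0$ in $L^2([2,3],H^1)$.
\end{prop}

\begin{proof}
We work on $[2,3]$. For $u\in\cS_A$ and large $N$, estimate (\ref{obs}) applied to $w=\Delta u$ gives
$$N^2\nor{P_Nu}{L^2L^2}\leq C\big(\nor{aP_N\Delta u}{L^2L^2}+N^{3/2}\nor{P_Nf(u)}{L^2L^{6/5}}+1\big).$$
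By the equation,
$$aP_N\Delta u=-iP_N(a\partial_tu)-i[a,P_N]\partial_tu+aP_Nf(u)+aP_Ng .$$
Since $\nor{\partial_tu}{L^2H^{-1}}\leq C$, the commutator term is bounded in $L^2L^2$ by (\ref{comm}). Also $\nor{P_Nf(u)}{2}\leq CN\nor{P_Nf(u)}{6/5}$. Dividing by $N$, squaring and summing, we obtain
$$\sum_{N\geq N_0}N^2\nor{P_Nu}{L^2L^2}^2\leq C\nor{a\partial_tu}{L^2H^{-1}}^2+C\sum_{N\geq N_0}N\nor{P_Nf(u)}{L^2L^{6/5}}^2+\frac C{N_0^2}.$$
Apply this to $u_n$. By (\ref{lin2}), the last two terms are small for large $N_0$, uniformly in $n$. For fixed $N_0$, the low frequencies of $u_n$ tend to $0$ by hypothesis.
\end{proof}

\section{Propagation of regularity and unique continuation}

Assumption \ref{gcc} is in force throughout this section. Functions that vanish on $\omega$ satisfy estimates without loss of derivatives.

\begin{lemma}\label{lmvanish}
Let $J$ be a bounded interval, and let $z\in L^\infty(J,H^1)$ satisfy $az=0$ and $i\partial_tz+\Delta z=G$. Then
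\begin{gather}
\nor{z}{L^2L^6}+\nor{z}{L^2H^{1/2}}\leq C\nor{G}{L^2L^{6/5}}+C_J\nor{z}{L^2L^2},\label{van1}\\
\nor{z}{L^2H^{5/2}}\leq C_J\big(\nor{G}{L^2H^2}+\nor{z}{L^2H^2}\big).\label{van2}
\end{gather}
Here $C$ is independent of $J$, and $C_J$ depends only on a lower bound for $|J|$.
\end{lemma}

\begin{proof}
We have $aP_Nz=[a,P_N]z$. For large $N$, (\ref{strichI}), (\ref{obs}) and (\ref{comm}) give
\begin{gather*}
\nor{P_Nz}{L^2L^6}+N^{1/2}\nor{P_Nz}{L^2L^2}\leq C\nor{P_NG}{L^2L^{6/5}}+CN^{-1/2}\nor{z}{L^2L^2},\\
N^{5/2}\nor{P_Nz}{L^2L^2}\leq CN^{-1/2}\big(\nor{G}{L^2H^2}+\nor{z}{L^2H^2}\big).
\end{gather*}
Add the squares, using (\ref{LP}). The low frequencies are bounded by $C_J\nor{z}{L^2L^2}$.
\end{proof}

\begin{prop}\label{propanalytic}
Let $u$ be as in Theorem \ref{thmuc}, and suppose that $u:I\to H^1$ is strongly continuous at $t_*$. Then, near $t_*$, $u$ is an analytic function of $t$ with values in $H^2$.
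\end{prop}

\begin{proof}
\emph{Step 1: $H^2$ regularity.} Given $\varepsilon>0$, there are $b\in C^\infty(M)$ and a relatively compact open interval $J\ni t_*$ in $I$ such that $\nor{u(t)-b}{6}\leq\varepsilon$ on $J$. For small $h$, let $z=(u(\cdot+h)-u)/h$ on $J\cap(J-h)$. Then $az=0$, and $G=i\partial_tz+\Delta z$ satisfies $|G|\leq C(1+|u|^4+|u(\cdot+h)|^4)|z|$. Hence
$$\nor{G}{6/5}\leq C\varepsilon^4\nor{z}{6}+C_b\nor{z}{2}.$$
If $\varepsilon$ is small, the first term is absorbed in (\ref{van1}). Interpolating $L^2$ between $H^{1/2}$ and $H^{-1}$, we get
$$\nor{z}{L^2L^6}\leq C\nor{z}{L^2H^{-1}}\leq C\nor{\partial_tu}{L^2(J,H^{-1})},$$
uniformly in $h$. Since $|\frac d{dt}\nor{z}{2}^2|\leq2\nor{G}{6/5}\nor{z}{6}$, $z$ is bounded in $L^\infty L^2$. Thus $\partial_tu\in L^\infty(J,L^2)$. Kato's inequality, applied to $-\Delta u+f(u)=i\partial_tu$, gives $(1-\Delta)|u|\leq|\partial_tu|$. The operator $(1-\Delta)^{-1}$ preserves positivity and maps $L^2$ to $L^\infty$. So $u$ is bounded, and the equation gives $u\in L^\infty(J,H^2)$.

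\emph{Step 2: smoothness in time.} Suppose $z\in L^\infty H^2$, $az=0$ and
$$i\partial_tz+\Delta z=V_1z+V_2\bar z+r,$$
with $V_1,V_2$ in a bounded subset of $L^\infty H^2$. As $H^2$ is an algebra, (\ref{van2}) and interpolation bound $\nor{z}{L^2H^2}$ by $C(\nor{z}{L^2L^2}+\nor{r}{L^2H^2})$. Duhamel's formula then gives
\begin{equation}\label{H2est}
\nor{z}{L^\infty H^2}\leq C\big(\nor{z}{L^\infty L^2}+\nor{r}{L^\infty H^2}\big).
\end{equation}
Assume $\partial_t^ju\in L^\infty(J,H^2)$ for $j<k$. By the equation, $\partial_t^ku\in L^\infty(J,L^2)$. The difference quotients of $\partial_t^{k-1}u$ satisfy an equation of the above form, with $V_1,V_2,r$ bounded uniformly in $h$. So (\ref{H2est}) gives $\partial_t^ku\in L^\infty(J,H^2)$. By induction this holds for all $k$.

\emph{Step 3: analyticity.} Multiply the norm of $H^2$ by a constant to make it submultiplicative. Set $m_k=\nor{\partial_t^ku}{L^\infty(J,H^2)}/k!$. Let $m=\sum m_k\zeta^k$, a formal series, and $\Phi(X)=X+\alpha X^3+\beta X^5$. For $k\geq1$, apply (\ref{H2est}) to $z=\partial_t^ku$, with $r=\partial_t^kf(u)-Df(u)z$. The constant does not depend on $k$. Writing $[\zeta^k]$ for the coefficient of $\zeta^k$, the equation and Leibniz' rule give
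$$\frac{\nor{z}{L^\infty L^2}}{k!}\leq C[\zeta^{k-1}]\big(m+\Phi(m)\big),\qquad\frac{\nor{r}{L^\infty H^2}}{k!}\leq[\zeta^k]\Phi(m)-\Phi'(m_0)m_k .$$
Thus $m_k\leq[\zeta^k]\Psi(\zeta,m-m_0)$, where
$$\Psi(\zeta,\nu)=C\zeta\big(m_0+\nu+\Phi(m_0+\nu)\big)+C\big(\Phi(m_0+\nu)-\Phi(m_0)-\Phi'(m_0)\nu\big).$$
This polynomial has nonnegative coefficients, and $\Psi(0,0)=\partial_\nu\Psi(0,0)=0$. So the bound for $m_k$ involves only $m_0,\dots,m_{k-1}$. By the implicit function theorem, $\nu=\Psi(\zeta,\nu)$ has an analytic solution $\nu=\sum_{k\geq1}\nu_k\zeta^k$ near $0$. By induction $m_k\leq\nu_k$, which proves analyticity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmuc}]
The function $\nor{u(t)}{H^1}$ is lower semicontinuous, hence continuous at a dense set of times $t_*$. At such a time $u$ is strongly continuous. By weak continuity, it is enough to prove that $u(t_*)=0$.

Near $t_*$, $z=\partial_tu$ solves $i\partial_tz+\Delta z=V_1z+V_2\bar z$, where $V_1,V_2$ are polynomials in $u,\bar u$. By Proposition \ref{propanalytic}, the Taylor coefficients $z_k$, $V_{1,k}$, $V_{2,k}$ at $t_*$ have $H^2$ norms at most $C^{k+1}$. Each $z_k$ vanishes on $\omega$, and
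$$\Delta z_k=-i(k+1)z_{k+1}+\sum_{j\leq k}\big(V_{1,j}z_{k-j}+V_{2,j}\overline{z_{k-j}}\big).$$
We use the global elliptic Carleman estimate \cite{FI,LRL}: there are a positive $\psi\in C^\infty(M)$ and constants $C,\tau_0$ such that
$$\tau^{3/2}\nor{e^{\tau\psi}v}{2}\leq C\nor{e^{\tau\psi}\Delta v}{2}$$
for all $\tau\geq\tau_0$ and all $v\in H^2(M)$ vanishing on $\omega$. Apply it to $z_k$ with parameter $\tau+k$, and put $y_k=\nor{e^{(\tau+k)\psi}z_k}{2}$. For some $C_1$ independent of $\tau$ and $k$, we have $y_k\leq e^{\tau\max\psi}C_1^{k+1}$ and
$$(\tau+k)^{3/2}y_k\leq C_1(k+1)y_{k+1}+\sum_{j\leq k}C_1^{j+1}y_{k-j}.$$
Multiply by $\rho^k$, with $\rho=1/(2C_1)$, and sum. All the series converge, and for $\tau\geq\max(1,\tau_0)$,
$$\tau^{1/2}\sum_k(k+1)\rho^ky_k\leq C\sum_k(k+1)\rho^ky_k ,$$
with $C$ independent of $\tau$. Taking $\tau$ large gives $z_k=0$ for all $k$. Hence $v=u(t_*)$ solves $-\Delta v+f(v)=0$. Pairing with $\bar v$ gives $v=0$.
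\end{proof}

\section{Stabilization}

\begin{prop}\label{propstab}
Suppose Assumption \ref{gcc} holds. For every $R>0$ there is $\theta_R\in\,]0,1[$ such that, for every dissipative solution and every $t\geq0$,
$$\cE(t)\leq R\quad\Longrightarrow\quad\cE(t+3)\leq\theta_R\,\cE(t).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmstab} (ii)]
By (\ref{diss}) and weak continuity,
\begin{equation}\label{H1E}
\nor{u(t)}{H^1}^2\leq2\cE(s)\qquad\text{for all }t\geq s .
\end{equation}
Also $\cE(0)\leq C_{R_0}\nor{u_0}{H^1}^2$. By Proposition \ref{propstab}, there is $k_0=k_0(R_0)$ such that $\cE(3k_0)\leq1$. Then $\cE(3k)\leq\theta_1^{k-k_0}\cE(0)$ for all $k\geq0$. The theorem follows with $\gamma=\frac16\log(1/\theta_1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propstab}]
Suppose the statement is false. After translations in time, we obtain weak solutions $u_n$ and functions $\cE_n$ satisfying (\ref{diss}), with
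$$0<\cE_n(0)\leq R,\qquad\cE_n(3)\geq(1-1/n)\cE_n(0).$$
Put $\rho_n^2=2\cE_n(0)$ and $v_n=u_n/\rho_n$. By (\ref{H1E}) and (\ref{diss}),
$$\nor{v_n(t)}{H^1}\leq1,\qquad\int_0^3\nor{a\partial_tv_n}{H^{-1}}^2\leq\frac1{2n}.$$
For $n\geq2$ and almost every $t\in[0,3]$, we also have
$$C_R\nor{u_n(t)}{H^1}^2\geq E(u_n(t))\geq\cE_n(3)/2\geq\rho_n^2/8 .$$
Therefore
\begin{equation}\label{lower}
\nor{v_n}{L^2([2,3],H^1)}\geq c_R>0 .
\end{equation}

The function $v_n$ solves (\ref{forced}) with the bounded coefficients $\alpha\rho_n^2$, $\beta\rho_n^4$ and the source $g_n=B\partial_tv_n$, which tends to $0$ in $L^2([0,3],H^1)$. So $v_n\in\cS_A$ for some $A$ and all large $n$. Along a subsequence, $\rho_n$ converges and $v_n\to v$ in $C([0,3],L^q)$ for all $q<6$. The limit is a weak solution of an equation of the form (\ref{nls}), and $a\partial_tv=0$. By Theorem \ref{thmuc}, $v=0$. Proposition \ref{propcompact} then contradicts (\ref{lower}).
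\end{proof}

\appendix
\section{Free waves beyond conjugate points}\label{appfree}

\begin{proof}[Proof of Lemma \ref{lmfree}]
(i) Put $h=1/L$. By compactness, it is enough to consider sequences $h\to0$, $t_h/h\to s\neq0$, $x_h\to x$ and $y_h\to y$. The kernel of $h^3P_Le^{it_h\Delta}$ at $(y_h,x_h)$ equals $(e^{it_h\Delta}\phi_h,\phi_h')_{L^2}$, where
$$\phi_h=h^{3/2}P_L\delta_{x_h},\qquad\phi_h'=h^{3/2}\widetilde P_L\delta_{y_h}.$$
Let $0\leq\theta\leq1$ be a smooth cut-off equal to $1$ near $y$. By (K), both families are bounded in $L^2$, and $(1-\theta)\phi_h'\to0$ in $L^2$. By Egorov's theorem, $\widetilde P_Le^{-it_h\Delta}\theta^2e^{it_h\Delta}\widetilde P_L$ is a semiclassical pseudodifferential operator up to $O(h)$ in operator norm. Composing with $P_L$ on both sides and evaluating the kernel at $(x_h,x_h)$ gives
$$\nor{\theta e^{it_h\Delta}\phi_h}{2}^2\longrightarrow(2\pi)^{-3}\int_{T_xM}\varphi(|\xi|^2)^2\,\theta^2\big(\exp_x(2s\xi)\big)\,d\xi .$$
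The closed set $\{\xi:\exp_x(2s\xi)=y\}$ meets each ray from the origin in a discrete set, so it has measure zero. Hence the integral tends to $0$ as the support of $\theta$ shrinks to $y$.

(ii) We use the duality argument for level sets, as in \cite{Bou}. Let $t_1<\dots<t_n$ be a maximal $L^{-2}$-separated family in the set to be estimated. That set has measure at most $2nL^{-2}$. Choose $x_j$ with $|P_Le^{it_j\Delta}\phi(x_j)|\geq\delta L^{1/2}$, and put $\psi_j=L^{-3/2}e^{-it_j\Delta}P_L\delta_{x_j}$. Then $|(L\widetilde P_L\phi,\psi_j)|\geq\delta$. By (\ref{disp}) and (i),
$$|(\psi_j,\psi_k)|\leq C(1+|j-k|)^{-3/2}+\varepsilon_L,$$
where $C$ depends only on $M$, and $\varepsilon_L\to0$ as $L\to\infty$ with $K$ fixed. Let $e=L^2\nor{\widetilde P_L\phi}{2}^2$, which is bounded. For suitable $c_j$ of modulus $1$, the Cauchy--Schwarz inequality gives
$$n^2\delta^2\leq e\,\Big\|\sum_jc_j\psi_j\Big\|_2^2\leq e\,(Cn+\varepsilon_Ln^2).$$
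For large $L$ we have $e\,\varepsilon_L\leq\delta^2/2$, so $n\leq2Ce\delta^{-2}$.
\end{proof}

\section{Weak solutions on $\R^3$}

Let $\beta\geq0$. By \cite{CKSTT}, equation (\ref{eucl}) defines a global flow $S(s)$ on $\dot H^1(\R^3)$, jointly continuous in time and data. Its trajectories $W$ conserve the energy and belong to $L^{10}(\R\times\R^3)$, and $e^{-is\Delta}W(s)$ converges in $\dot H^1$ as $s\to-\infty$. We need the same conclusion for weak solutions. Their uniqueness is due to X.~Chen, J.~Holmer and S.~Shen \cite{CHS}. For completeness, we include a short proof of the form we use.

\begin{prop}\label{propeucl}
Let $U:\,]-\infty,0]\to\dot H^1(\R^3)$ be a bounded, weakly continuous solution of (\ref{eucl}). Then $U(s)=S(s)U(0)$. In particular, if $U\neq0$, then $e^{-is\Delta}U(s)$ has a nonzero limit in $\dot H^1$ as $s\to-\infty$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the closed set of times having no relative neighborhood on which $U$ is a trajectory of $S$. By weak continuity, $U$ is a trajectory on the closure of each component of the complement of $\Sigma$. Suppose $\Sigma\neq\emptyset$. The norm of $U$ is lower semicontinuous, so by Baire's theorem $U|_\Sigma$ is strongly continuous at some $s_*\in\Sigma$.

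For any $s$, let $s'$ be the point of $\Sigma$ between $s$ and $s_*$ that is closest to $s$. Then $U(s)=S(s-s')U(s')$. Hence $U$ itself is strongly continuous at $s_*$.

Let $W(s)=S(s-s_*)U(s_*)$ and $D=U-W$. Then $D(s_*)=0$ and
$$|i\partial_sD+\Delta D|\leq C(|W|^4+|D|^4)|D|\in L^\infty L^{6/5}.$$
On a bounded interval around $s_*$, the Strichartz estimates \cite{KT} show that $X=\nor{D}{L^2L^6}+\nor{D}{L^{10/3}L^{10/3}}$ is finite and that
$$X\leq C\big(\nor{D}{L^\infty L^6}^4+\nor{W}{L^{10}L^{10}}^4\big)X .$$
If the interval is short enough, this forces $X=0$, contradicting $s_*\in\Sigma$. So $\Sigma$ is empty. Finally, if $e^{-is\Delta}U(s)\to0$ in $\dot H^1$, the conserved energy is zero and $U=0$.
\end{proof}

\end{document}
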